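\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{theorem}
\DeclarePairedDelimiter\floor{\lfloor}{\rfloor}

\def\Pic{\operatorname{Pic}}
\def\Sym{\operatorname{Sym}}
\def\Spec{\operatorname{Spec}}
\def\GL{\operatorname{GL}}
\def\PP{\mathbb{P}}
\def\ZZ{\mathbb{Z}}
\def\cO{\mathcal{O}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cI{\mathcal{I}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\phi{\varphi}

\begin{document}
\title{Barth--Larsen theorems in positive characteristic}
\author{Claude}
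\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Barth and Larsen, a smooth complex subvariety of projective space of codimension $c$ and dimension $n\geq c+2$ has Picard group generated by the hyperplane class. In characteristic $p$, this has been known only up to a finite $p$-group. We prove that this group is zero. We also prove Kodaira--Akizuki--Nakano vanishing, and Barth's theorem for Hodge and integral crystalline cohomology, in degrees at most $\lfloor (n-1)/c\rfloor$, and we find the sharp bound on the Frobenius amplitude of a $p$-ample vector bundle. The method resembles the diagonal argument behind the bounds of Faltings and Batavia on cohomological dimension.
\end{abstract}
\maketitle

\section{Introduction}

Subvarieties of small codimension in projective space resemble complete intersections in many ways. The resemblance was discovered by Barth, and it is part of the evidence for Hartshorne's conjecture on complete intersections \cite{Ha}. Its $p$-primary and coherent aspects in characteristic $p$ are much less well understood than the rest.

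Let $X\subset\PP^N$ be a smooth subvariety of dimension $n$ and codimension $c\geq1$. Over the complex numbers, Barth \cite{Barth} showed that $X$ and $\PP^N$ have the same rational cohomology in degrees at most $n-c$, and Larsen \cite{Larsen} proved this with integer coefficients. Two consequences make sense over any field:
$$H^1(X,\cO_X)=0\ \text{ if } n\geq c+1,\qquad \Pic(X)=\ZZ\cdot\cO_X(1)\ \text{ if } n\geq c+2.$$
Ogus \cite{Ogus} gave an algebraic treatment in characteristic zero.

The problem of extending these statements to characteristic $p$ dates from the 1970s. Hartshorne and Speiser \cite{HS} studied the part of $H^i(X,\cO_X)$ on which Frobenius is bijective. Speiser \cite{Sp1} and Fulton and Hansen \cite{FH} proved that $X$ is simply connected if $n>c$. Lyubeznik \cite{Lyu} proved Barth-type theorems for \'etale cohomology; see also \cite{Bon}. For $n\geq c+2$, the outcome of \cite{Sp2} and \cite[\S11]{Lyu} is that $\Pic(X)/\ZZ\cdot\cO_X(1)$ is a finite $p$-group. Hoobler \cite{Hoo} bounded the exponent of this group under additional vanishing hypotheses. To our knowledge, it has remained open whether the group is zero and whether the Picard scheme is reduced. The recent preprint \cite{Deg}, for example, uses the Barth--Larsen theorem in characteristic zero and a different argument in characteristic $p$. We settle both questions, and we allow singularities.

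Throughout, $k$ is an algebraically closed field of characteristic $p>0$, schemes are of finite type over $k$, and varieties are integral.

\begin{maintheorem}\label{main:pic}(cf. Theorem \ref{thm:pic})
Let $X\subset\PP^N_k$ be a normal closed subvariety of dimension $n$ and codimension $c\geq 1$.
\begin{enumerate}
\item If $n\geq c+1$, then $H^1(X,\cO_X)=0$ and $\Pic(X)/\ZZ\cdot\cO_X(1)$ is torsion-free.
\item If $n\geq c+2$ and $X$ is a local complete intersection, then $\Pic(X)=\ZZ\cdot\cO_X(1)$.
\end{enumerate}
\end{maintheorem}

Plane cubics and the Segre threefold in $\PP^5$ show that neither inequality can be weakened.

In higher degrees, a basic obstacle is that Kodaira vanishing fails in characteristic $p$ \cite{Ray}, even for very ample line bundles \cite{LR}. It can be recovered under lifting or splitting hypotheses on $X$ \cite{DI,MR,IY}. We show that small codimension alone suffices in a range of degrees.

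\begin{maintheorem}\label{main:hodge}(cf. Theorem \ref{thm:hodge} and Corollary \ref{cor:crys})
Let $X\subset\PP^N_k$ be a smooth closed subvariety of dimension $n\geq1$ and codimension $c\geq1$. If
$$i+j\leq\floor*{\frac{n-1}{c}},$$
then $H^i(X,\Omega^j_X(-w))=0$ for all $w\geq1$, and $H^i(\PP^N,\Omega^j_{\PP^N})\to H^i(X,\Omega_X^j)$ is an isomorphism. Moreover, $X$ and $\PP^N$ have the same de Rham and integral crystalline cohomology in degrees at most $\floor{(n-1)/c}$.
\end{maintheorem}

There is no restriction on $p$ or on the degree of $X$. The condition agrees with Barth's when $i+j=1$ or $c=1$. In general our range is smaller than his, and we do not know the optimal range for subvarieties of $\PP^N$. The vanishing theorem underlying the proof is sharp for subvarieties of Grassmannians (Example \ref{ex:sharp}).

The same number governs the \textit{Frobenius amplitude} $\phi(E)$ of a vector bundle $E$ (Definition \ref{def:amp}). In characteristic zero, Arapura \cite{Ara} proved that $\phi(E)$ is less than the rank if $E$ is ample. In characteristic $p$, Litt \cite{Litt} obtained bounds under additional hypotheses, while the general bound of Arapura and Keeler \cite{Ara,Kee} is $\phi(E)\leq\dim X-1$.

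\begin{maintheorem}\label{main:amp}(cf. Theorem \ref{thm:amp})
Let $E$ be a $p$-ample vector bundle of rank $c\geq1$ on a projective $k$-scheme of dimension $n\geq1$. Then
$$\phi(E)\leq n-1-\floor*{\frac{n-1}{c}}.$$
For all $p$, $n$ and $c$, equality is attained on a smooth variety. In particular, Arapura's bound by the rank fails in every positive characteristic.
\end{maintheorem}

Our bounds resemble the bound $d-\floor{(d-1)/c}$ on the cohomological dimension of an ideal of big height $c$ in a $d$-dimensional regular local ring. It is due to Faltings \cite{Fal} in equal characteristic and to Batavia \cite{Bat} in unramified mixed characteristic. The idea in \cite[\S2]{Bat} is to form a tensor product over the base, count the generators of the diagonal ideal, and use the count to kill terms of a spectral sequence. Our proofs involve similar counts, as follows.

\begin{enumerate}
\item The total space of a globally generated bundle $E$ of rank $c$ is covered by a trivial bundle. In the $(r+1)$-fold fiber product of this cover, the diagonal ideal has $rc$ generators. The descent spectral sequence then gives a form of Serre vanishing that is uniform over all polynomial functors of $E^*$, in degrees $i$ with $ic<n$.
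\item We take $E$ to be the normal bundle of $X$ twisted by $\cO(-1)$. The layers of all Frobenius thickenings of $X$ are twists of polynomial functors of $E^*$. A Frobenius splitting of the \emph{ambient} space therefore turns the asymptotic statement into Theorem \ref{main:hodge}.
\item For Theorem \ref{main:pic}, we work with the affine cone over $X$, where the diagonal has $N+1$ equations. Counting them excludes \'etale covers, as in \cite{FH}. The same count on the tangent bundle of the cone excludes inseparable covers.
\end{enumerate}

Section \ref{sec:uniform} contains the uniform vanishing theorem. Theorems \ref{main:pic} and \ref{main:hodge} are proved in Section \ref{sec:barth}. Section \ref{sec:amp} treats Frobenius amplitude and sharpness, and Section \ref{sec:questions} lists what remains open.

\section{The Uniform Vanishing Theorem}\label{sec:uniform}

The goal of this section is Theorem \ref{thm:uniform}, which deduces vanishing for an infinite family of bundles from vanishing for finitely many. We first describe the family. The letter $q$ always denotes a power $p^e$, and $F$ is the absolute Frobenius. For a vector bundle $W$, we write $W^{(q)}=F^{e*}W$.

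\begin{definition}
A finite-dimensional representation $M$ of $\GL_c$ over $k$ is \textit{polynomial} if the entries of the matrix by which $g$ acts are polynomials in the entries of $g$. For a vector bundle $W$ of rank $c$, let $M(W)$ be the bundle obtained by applying $M$ to the transition matrices of $W$. This construction is exact in $M$.
\end{definition}

\begin{remark}\label{rmk:poly}
We use the following facts freely.
\begin{enumerate}
\item Subrepresentations, quotients, direct sums and tensor products of polynomial representations are polynomial. Thus $\Sym^lW$ and $\Gamma^lW=(\Sym^l(W^*))^*$ have the form $M(W)$ with $M$ polynomial.
\item Raising the matrix entries of a polynomial representation $M$ to the $q$-th power gives a polynomial representation $M^{(q)}$, and $M(W)^{(q)}=M^{(q)}(W)$.
\item The inclusion $W^{(q)}\subseteq\Sym^qW$ comes from an inclusion of representations. Hence the degree $l$ part $T^l_qW$ of the algebra $\Sym W/(W^{(q)})$ also comes from a polynomial representation.
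\item If $L$ is a line bundle, then $T_q^l(W\otimes L)=T^l_qW\otimes L^l$, and likewise for $\Gamma^l$.
\end{enumerate}
\end{remark}

\begin{lemma}\label{lem:embed}
Every polynomial representation $M$ of $\GL_c$ embeds in a finite direct sum of representations $\Sym^{a_1}(k^c)\otimes\dots\otimes\Sym^{a_c}(k^c)$.
\end{lemma}
\begin{proof}
This is standard. Let $\GL_c$ act by right translation on the ring of polynomial functions on $c\times c$ matrices. Grouping the variables by rows identifies this ring with $(\Sym k^c)^{\otimes c}$. Each $\lambda\in M^*$ gives an equivariant map $m\mapsto(g\mapsto\lambda(gm))$ from $M$ to this ring. Evaluation at the identity shows that these maps are jointly injective as $\lambda$ runs through a basis.
\end{proof}

\begin{lemma}\label{lem:diagonal}
Let $E$ be a globally generated vector bundle of rank $c\geq1$ on a scheme $X$. There is a locally split exact sequence of locally free sheaves, of possibly infinite rank,
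$$0\to(\Sym E^*)^{\otimes c}\to D^0\to D^1\to\cdots$$
in which each $D^r$ has a resolution
$$0\to K_{rc}\to\dots\to K_1\to K_0\to D^r\to0$$
with $K_a$ a direct sum of copies of $\bigwedge^a\big((E^*)^{\oplus r}\big)$.
\end{lemma}
\begin{proof}
Choose a finite-dimensional vector space $V$ and a surjection $V\otimes_k\cO_X\to E$. Then $E^*$ is a subbundle of $V^*\otimes_k\cO_X$, and we obtain a map of $\cO_X$-algebras
$$A:=\Sym E^*\longrightarrow B:=(\Sym V^*)\otimes_k\cO_X.$$
Let $C^\bullet$ be its Amitsur complex, so that $C^r=B\otimes_A\dots\otimes_AB$ with $r+1$ factors. Locally on $X$, the algebra $B$ is a polynomial ring over $A$, so $A\to B$ has an algebra retraction. Hence $A\to C^\bullet$ is locally a homotopy equivalence.

We compare $C^r$ with the tensor product $B^{\otimes(r+1)}$ over $\cO_X$, which is a free $\cO_X$-module. We have $C^r=B^{\otimes(r+1)}/\Delta_r$, where the diagonal ideal $\Delta_r$ is generated by the subbundle of linear forms
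$$(E^*)^{\oplus r}\longrightarrow (V^*)^{\oplus(r+1)}\otimes_k\cO_X,\qquad(\xi_1,\dots,\xi_r)\longmapsto\Big(-\sum\xi_j,\ \xi_1,\dots,\xi_r\Big).$$
Locally, $\Delta_r$ is generated by $rc$ of the variables of a polynomial ring. So $C^r$ is locally free, and it is resolved by the Koszul complex $\bigwedge^\bullet((E^*)^{\oplus r})\otimes B^{\otimes(r+1)}$.

Let $D^\bullet$ be the tensor product over $\cO_X$ of $c$ copies of $C^\bullet$. Then $A^{\otimes c}\to D^\bullet$ is locally a homotopy equivalence, and
$$D^r=\bigoplus_{r_1+\dots+r_c=r}C^{r_1}\otimes\dots\otimes C^{r_c}.$$
Each summand is resolved by the tensor product of the Koszul resolutions of its factors. This resolution has the required form, because $\bigotimes_j\bigwedge^\bullet((E^*)^{\oplus r_j})=\bigwedge^\bullet((E^*)^{\oplus r})$.
\end{proof}

\begin{theorem}\label{thm:uniform}
Let $E$ be a globally generated vector bundle of rank $c\geq1$ on a scheme $X$, and let $n\geq1$ be an integer. Let $\cF\in D^b_{\mathrm{coh}}(X)$ have no cohomology sheaves in negative degrees. Assume that
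$$H^j\Big(X,\textstyle\bigwedge^a\big((E^*)^{\oplus r}\big)\otimes\cF\Big)=0\quad\text{whenever } j<n \text{ and } 0\leq a\leq rc<n.$$
Then $H^i(X,M(E^*)\otimes\cF)=0$ for every polynomial representation $M$ and every $i$ with $ic<n$.
\end{theorem}
\begin{proof}
Take $D^\bullet$ as in Lemma \ref{lem:diagonal}. Let $r,j\geq0$ satisfy $j+rc<n$. Cohomology commutes with direct sums, so the hypothesis gives $H^{j+a}(X,K_a\otimes\cF)=0$ for $0\leq a\leq rc$. Therefore $H^j(X,D^r\otimes\cF)=0$.

Now consider the first quadrant spectral sequence
$$E_1^{r,j}=H^j(X,D^r\otimes\cF)\Longrightarrow H^{r+j}\big(X,(\Sym E^*)^{\otimes c}\otimes\cF\big).$$
If $r+j=i$ and $ic<n$, then $j+rc\leq ic<n$, so $E_1^{r,j}=0$. This proves the theorem for the representations $\Sym^{a_1}\otimes\dots\otimes\Sym^{a_c}$.

For general $M$ we use induction on $i$, the case $i<0$ being clear. By Lemma \ref{lem:embed}, there is an exact sequence $0\to M\to M'\to M''\to0$ where the theorem holds for $M'$ and $M''$ is polynomial. The outer terms of
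$$H^{i-1}(X,M''(E^*)\otimes\cF)\to H^i(X,M(E^*)\otimes\cF)\to H^i(X,M'(E^*)\otimes\cF)$$
vanish, and hence so does the middle one.
\end{proof}

\begin{corollary}\label{cor:serre}
Let $X$ be a projective scheme of dimension $n\geq1$, let $E$ be globally generated of rank $c\geq1$, and let $L$ be an ample line bundle.
\begin{enumerate}
\item For each coherent sheaf $\cG$ there is an integer $w_0$ such that
$$H^{n-i}(X,M(E^*)^*\otimes\cG\otimes L^w)=0$$
for all $w\geq w_0$, all polynomial $M$, and all $i$ with $ic<n$.
\item If $X$ is Cohen--Macaulay of pure dimension $n$, there is an integer $w_0$ such that $H^i(X,M(E^*)\otimes L^{-w})=0$ for all $w\geq w_0$, all polynomial $M$, and all $i$ with $ic<n$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $\omega_X^\bullet$ be the dualizing complex of $X$ over $k$. The complex $\cF=R\mathcal{H}om(\cG\otimes L^w,\omega_X^\bullet)[-n]$ has cohomology in degrees $0,\dots,n$. For a vector bundle $W$, the space $H^j(X,W\otimes\cF)$ is dual to $H^{n-j}(X,W^*\otimes\cG\otimes L^w)$. The hypothesis of Theorem \ref{thm:uniform} involves only finitely many bundles, so it holds for $w\gg0$ by Serre vanishing. This gives (1). For (2), take $\cG=\omega_X$ and apply Serre duality.
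\end{proof}

\section{Subvarieties of small codimension}\label{sec:barth}

Here we prove Theorems \ref{main:pic} and \ref{main:hodge}. The first step is to remove the constant $w_0$ from Corollary \ref{cor:serre}. Recall that a variety $P$ is \textit{$F$-split} if $\cO_P\to F_*\cO_P$ splits as a map of $\cO_P$-modules. Projective spaces and Grassmannians are $F$-split \cite{MR}.

\begin{theorem}\label{thm:kodaira}
Let $P$ be a smooth projective $F$-split variety with an ample line bundle $\cO(1)$. Let $X\subseteq P$ be a closed local complete intersection of pure dimension $n\geq1$, and let $E$ be a globally generated bundle of rank $c\geq1$ on $X$. Assume either that $X=P$ or that the normal bundle of $X$ in $P$ is $E(1)$. Then
$$H^i(X,M(E^*)(-w))=0$$
for all $w\geq1$, all polynomial $M$, and all $i$ with $ic<n$.
\end{theorem}
\begin{proof}
Let $\cG$ be a vector bundle on $X$, viewed as a sheaf on $P$. Since $F$ is affine, $\cG\otimes F^e_*\cO_P=F^e_*F_P^{e*}\cG$. The splitting therefore shows that the natural map
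\begin{equation}\label{eq:split}
H^i(X,\cG)\longrightarrow H^i(P,F_P^{e*}\cG)
\end{equation}
is injective. Take $\cG=M(E^*)(-w)$, and choose $q\geq w_0$, with $w_0$ as in Corollary \ref{cor:serre}(2). If $X=P$, then $F_P^{e*}\cG=M^{(q)}(E^*)(-qw)$, and we are done.

Otherwise, let $\cI$ be the ideal sheaf of $X$, and let $X_q$ be the subscheme defined by $\cI^{[q]}$. The sheaf $F_P^{e*}\cG$ is a vector bundle on $X_q$ whose restriction to $X$ is $\cG^{(q)}$. Since $\cI$ is locally generated by a regular sequence, the $\cI$-adic filtration of $\cO_{X_q}$ has graded pieces $T_q^l(\cI/\cI^2)$. As $\cI/\cI^2=E^*(-1)$, the $\cI$-adic filtration of $F_P^{e*}\cG$ has graded pieces
\begin{equation}\label{eq:layers}
\cG^{(q)}\otimes T_q^l(E^*)(-l),\qquad 0\leq l\leq c(q-1).
\end{equation}
For our choice of $\cG$, these are $(M^{(q)}\otimes T^l_q)(E^*)(-qw-l)$. They have no $H^i$ by Corollary \ref{cor:serre}(2), because $w_0$ does not depend on the representation. So the target of \eqref{eq:split} is zero.
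\end{proof}

If $X\subset\PP^N$ is smooth with normal bundle $\cN$, then $E=\cN(-1)$ is a quotient of $T_{\PP^N}(-1)|_X$. It is thus globally generated, and Theorem \ref{thm:kodaira} applies. To treat the untwisted structure sheaf, we need Faltings' inductive criterion, whose mixed characteristic form is the main tool of \cite{Bat}.

\begin{theorem}[{\cite[Satz 1]{Fal}}]\label{thm:faltings}
Let $A$ be a complete regular local ring containing a field, let $J$ be an ideal whose minimal primes have height $c$, and let $\nu>c$. Suppose that $H^j_J(A)_{\mathfrak p}=0$ whenever $j\geq\nu-s$ and $\dim(A/\mathfrak p)\geq s+1$ for some $s$ with $1\leq s\leq c-1$. Then $H^j_J(A)=0$ for all $j\geq\nu$.
\end{theorem}

\begin{lemma}\label{lem:structure}
Let $X\subset\PP^N$ be a smooth closed subvariety of dimension $n$ and codimension $c\geq1$. Then $H^i(X,\cO_X)=0$ whenever $0<ic<n$.
\end{lemma}
\begin{proof}
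We use \eqref{eq:split} and \eqref{eq:layers} with $\cG=\cO_X$. The $e$-th power of Frobenius on $H^i(X,\cO_X)$ factors as
$$H^i(X,\cO_X)\longrightarrow H^i(X_q,\cO_{X_q})\xrightarrow{\ \rho_q\ }H^i(X,\cO_X),$$
where the first map is injective and $\rho_q$ is restriction. The kernel of $\cO_{X_q}\to\cO_X$ is filtered by the bundles $T^l_q(E^*)(-l)$ with $l\geq1$, so $\rho_q$ is injective by Theorem \ref{thm:kodaira}. An injective $q$-linear endomorphism of a finite-dimensional $k$-vector space is bijective. Hence every $\rho_q$ is bijective.

Let $J\subset S=k[x_0,\dots,x_N]$ be the homogeneous ideal of $X$. As $i\geq1$, graded local duality identifies the dual of $H^i(X_q,\cO_{X_q})$ with $\operatorname{Ext}_S^{N-i}(S/J^{[q]},S)_{-N-1}$. Passing to the direct limit over $q$ gives
$$H^i(X,\cO_X)^*\cong H^{N-i}_J(S)_{-N-1}.$$
Away from the vertex, $J$ is locally generated by $c$ elements. So Theorem \ref{thm:faltings} applies with $\nu=2c$ to the completion of $S$ at the vertex, and the graded module $H^j_J(S)$ vanishes for $j\geq2c$. Finally, $n-c\geq(i-1)c+1\geq i$, so $N-i\geq2c$.
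\end{proof}

\begin{theorem}\label{thm:hodge}
Let $X\subset P=\PP^N$ be a smooth closed subvariety of dimension $n\geq1$ and codimension $c\geq1$, and set $t=\floor{(n-1)/c}$. For every $w\geq0$, the map
$$H^i(P,\Omega_P^j(-w))\longrightarrow H^i(X,\Omega^j_X(-w))$$
is bijective for $i+j\leq t$ and injective for $i+j=t+1$. In particular, $H^i(X,\Omega_X^j(-w))=0$ for $w\geq1$ and $i+j\leq t$.
\end{theorem}
\begin{proof}
Say that a coherent sheaf $\cG$ on $P$ satisfies $(V_s)$ if $H^i(P,\cG(-w))=0$ for all $i\leq s$ and $w\geq0$. If $\cG$ satisfies $(V_s)$, then so does $\cG\otimes\Omega_P^a$ for all $a$. This follows by induction on $a$ from the locally split sequences
$$0\to\Omega^a_P\to\cO_P(-a)^{\oplus\binom{N+1}{a}}\to\Omega_P^{a-1}\to0.$$

Let $\cK^j$ be the kernel of $\Omega_P^j\to\Omega^j_X$. We must show that $\cK^j$ satisfies $(V_{t+1-j})$. There is an exact sequence
$$0\to\cI\otimes\Omega^j_P\to\cK^j\to\overline{\cK}^j\to0,\qquad\overline{\cK}^j=\ker(\Omega^j_P|_X\to\Omega_X^j).$$
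We have $t+1\leq n<N$ and $H^0(X,\cO_X)=k$. Together with Theorem \ref{thm:kodaira} and Lemma \ref{lem:structure}, this shows that $\cI$ satisfies $(V_{t+1})$. Hence so does $\cI\otimes\Omega_P^j$. Since $\overline{\cK}^0=0$, it remains to treat $\overline{\cK}^j$ for $j\geq1$.

In every characteristic there is an exact sequence
$$0\to\Gamma^j\cN^*\to\Gamma^{j-1}\cN^*\otimes\Omega_P^1\to\dots\to\cN^*\otimes\Omega_P^{j-1}\to\Omega^j_P|_X\to\Omega_X^j\to0.$$
Indeed, locally $T_P|_X=T_X\oplus\cN$, so the Koszul complex $\bigwedge^\bullet T_P|_X\otimes\Sym\cN$ has homology $\bigwedge^\bullet T_X$; the displayed sequence is obtained by dualizing its part of total degree $j$. For $b\geq1$, the bundle $\Gamma^b\cN^*=\Gamma^b(E^*)(-b)$ satisfies $(V_t)$ by Theorem \ref{thm:kodaira}. Thus $\overline{\cK}^j$ has a left resolution of length $j-1$ by sheaves satisfying $(V_t)$, and so it satisfies $(V_{t+1-j})$.

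The last assertion follows because $\cO_P(-1)$, and hence $\Omega_P^j(-1)$, satisfies $(V_{N-1})$.
\end{proof}

\begin{corollary}\label{cor:crys}
Keep the notation of Theorem \ref{thm:hodge}.
\begin{enumerate}
\item Restriction from $P$ to $X$ is an isomorphism on $H^i_{\mathrm{dR}}(-/k)$ and on $H^i_{\mathrm{crys}}(-/W(k))$ for $i\leq t$. The module $H^{t+1}_{\mathrm{crys}}(X/W(k))$ is torsion-free.
\item If $n>2c$, then the Brauer group of $X$ has no $p$-torsion.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) The kernel $\cK^\bullet$ of $\Omega^\bullet_P\to\Omega_X^\bullet$ has no hypercohomology in degrees at most $t+1$, which gives the de Rham statement. Let $C$ be the cone of restriction on crystalline cohomology. It is a perfect complex over $W(k)$, and $C\otimes^{\mathbb L}k$ is the corresponding cone for de Rham cohomology \cite[\S7]{BO}. So $C$ is represented by a complex of free modules in degrees at least $t+1$. Hence $H^i(C)=0$ for $i\leq t$ and $H^{t+1}(C)$ is torsion-free. The claim follows, as the crystalline cohomology of $P$ is torsion-free.

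(2) Here $t\geq2$. Let $Z^1$ be the sheaf of closed one-forms, $\iota$ its inclusion in $\Omega_X^1$, and $\mathcal C$ the Cartier operator. By \cite[III.4.14]{Mil}, there are exact sequences of \'etale sheaves
$$0\to\mathbb G_m\xrightarrow{p}\mathbb G_m\to\Omega^1_{\log}\to0,\qquad0\to\Omega^1_{\log}\to Z^1\xrightarrow{\mathcal C-\iota}\Omega^1_X\to0.$$
Since $H^0(\Omega_X^1)=H^0(\Omega_X^2)=0$, both maps $H^1(\Omega^1_{\log})\to H^1(Z^1)\to H^1(\Omega_X^1)$ are injective. Let $\eta\in H^1(Z^1)$ be the class of $\cO_X(1)$. Then $\mathcal C\eta=\iota\eta$ is a basis of $H^1(\Omega_X^1)$, so $H^1(Z^1)=k\eta$ and $(\mathcal C-\iota)(\lambda\eta)=(\lambda^{1/p}-\lambda)\iota\eta$. Therefore $H^1(\Omega^1_{\log})=\mathbb F_p\eta$. Thus $\Pic(X)$ surjects onto this group, and $p$ is injective on $H^2(X,\mathbb G_m)$.
\end{proof}

We turn to Picard groups. For smooth $X$, the vanishing needed at the prime $p$ is contained in Theorem \ref{thm:hodge} with $t\geq1$. In this degree there is also a direct argument, which covers singular varieties. Let $R$ be the homogeneous coordinate ring of a subvariety $X\subset\PP^N$, and let $Y$ be the complement of the vertex in $\Spec R\subset\mathbb A^{N+1}$. Sections of $\cO_X(a)$ are functions on $Y$ that are homogeneous of degree $a$. We need two classical results.

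\begin{theorem}[{\cite[Expos\'e XIII, Th\'eor\`eme 2.1]{SGA2}}]\label{thm:connected}
Let $D$ be a complete Noetherian local domain, and let $\Delta$ be a proper ideal generated by at most $\dim(D)-2$ elements. Then the punctured spectrum of $D/\Delta$ is connected.
\end{theorem}

\begin{theorem}[{\cite[Theorem 9.6.3]{Kle}}]\label{thm:index}
Let $X$ be a projective variety of dimension $n\geq2$ with hyperplane class $h$. If a Cartier divisor $D$ satisfies $D\cdot h^{n-1}=D^2\cdot h^{n-2}=0$, then a positive multiple of $D$ is algebraically equivalent to zero.
\end{theorem}

The first of the next two lemmas is a known form of the Fulton--Hansen argument; compare \cite{FH,Bad}. The second uses the tangent variety in the way that Bogomolov and De Oliveira \cite{BdO} use it for symmetric differentials over $\mathbb C$; see also \cite{Sch}.

\begin{lemma}\label{lem:etale}
Let $X\subset\PP^N$ be a closed subvariety of dimension $n$ and codimension $c<n$. Let $R\subseteq R'$ be a finite extension of graded domains, where $R'$ may have fractional degrees. Let $G$ be a finite group of graded $R$-automorphisms of $R'$ such that $\Spec R'\to\Spec R$ is a $G$-torsor over $Y$. Then $G$ is trivial.
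\end{lemma}
\begin{proof}
Being a domain finite over $R$, the ring $R'$ is nonnegatively graded with $R'_0=k$. So $R'\otimes_kR'$ is a nonnegatively graded domain of dimension $2n+2$. Its completion $D$ at the vertex is the product of its graded pieces, and hence is a domain. The ideal $\Delta=(x_j\otimes1-1\otimes x_j)$ has $N+1\leq2n$ generators, so the punctured spectrum of $D/\Delta$ is connected by Theorem \ref{thm:connected}.

On the other hand, $V(\Delta)$ is the union of the graphs of the elements of $G$. These have positive dimension, pass through the vertex, and are disjoint away from it. So there is only one of them.
\end{proof}

\begin{lemma}\label{lem:forms}
Let $X\subset\PP^N$ be a closed subvariety of dimension $n$ and codimension $c<n$. Let $\omega$ be a rational one-form on $Y$. Suppose that, locally on $X$, we can write $\omega=\sum_ja_j\,dx_j$ with $a_j$ regular sections of $\cO_X(-1)$. Then $\omega=0$.
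\end{lemma}
\begin{proof}
For a smooth point $x\in X$, the subspace $T_yY\subseteq\mathbb A^{N+1}$ is the same for all $y\in Y$ above $x$. Let $T\subseteq X\times\mathbb A^{N+1}$ be the closure of the set of pairs $(x,v)$ with $x$ smooth and $v\in T_yY$. It is a variety of dimension $2n+1$.

The expressions $\sum_ja_jv_j$ are local sections of the pullback of $\cO_X(-1)$ to $T$. Over smooth points they compute $\omega_y(v)$, so they glue to a global section $\sigma$.

A fiber of $T\to\mathbb A^{N+1}$ is cut out by $N+1$ equations. Each of its irreducible components is therefore a closed subvariety of $X$ of dimension at least $2n-N=n-c\geq1$. On such a variety, $\cO(-1)$ has no nonzero sections. Hence $\sigma$ vanishes at every closed point of $T$, and $\omega=0$.
\end{proof}

A local section $u$ of $\cO_X(a)$ is locally a quotient of homogeneous polynomials. So $du=\sum_ja_j\,dx_j$ with $a_j$ local sections of $\cO_X(a-1)$. Thus $du$ has the local form required in Lemma \ref{lem:forms} if $a=0$, and $du/u$ has that form if $u$ is nowhere zero.

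\begin{theorem}\label{thm:pic}
Let $X\subset\PP^N$ be a normal closed subvariety of dimension $n$ and codimension $c\geq1$.
\begin{enumerate}
\item If $n\geq c+1$, then $H^1(X,\cO_X)=0$ and $\Pic(X)/\ZZ\cdot\cO_X(1)$ is torsion-free.
\item If $n\geq c+2$ and $X$ is a local complete intersection, then $\Pic(X)=\ZZ\cdot\cO_X(1)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume $n\geq c+1$. We may suppose that $x_0\neq0$ in $R$, so that $k(Y)=k(X)(x_0)$. Since $k$ is perfect, an element of $k(Y)$ with zero differential is a $p$-th power. Moreover, if a power of $g\in k(Y)^\times$ is homogeneous, then so is $g$, by unique factorization in $k(X)[x_0]$.

We first show that Frobenius is injective on $H^1(X,\cO_X)$. Let $(f_{\alpha\beta})$ be a \v Cech cocycle with $f_{\alpha\beta}^p=g_\alpha-g_\beta$ for regular functions $g_\alpha$. The forms $dg_\alpha$ agree, so they vanish by Lemma \ref{lem:forms}. Thus $g_\alpha=h_\alpha^p$ with $h_\alpha\in k(X)$, and $h_\alpha$ is regular because $X$ is normal. So $f_{\alpha\beta}=h_\alpha-h_\beta$ is a coboundary.

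It follows that $H^1(X,\cO_X)$ is spanned by classes fixed by Frobenius. By Artin--Schreier theory, a nonzero fixed class gives a connected \'etale $\ZZ/p$-torsor $X'\to X$. Then $X'$ is normal, hence integral, and $R'=\bigoplus_{a\geq0}H^0(X',\cO_{X'}(a))$ contradicts Lemma \ref{lem:etale}. Therefore $H^1(X,\cO_X)=0$.

Next, let $\ell$ be a prime and $D$ a Cartier divisor with $\cO_X(\ell D)\cong\cO_X(a)$. Write $D_Y$ for its pullback to $Y$. Then $\ell D_Y=\operatorname{div}(f)$ for some $f\in k(Y)$ that is homogeneous of degree $a$. If $g_\alpha\in k(X)$ are local equations for $D$, then $f=u_\alpha g_\alpha^\ell$ with $u_\alpha$ a nowhere vanishing local section of $\cO_X(a)$. We claim that $f$ is an $\ell$-th power in $k(Y)$.

\smallskip
\noindent\textbf{Case 1:} $\ell=p$.

We have $df/f=du_\alpha/u_\alpha$ for every $\alpha$. Lemma \ref{lem:forms} gives $df=0$, so $f$ is a $p$-th power.

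\smallskip
\noindent\textbf{Case 2:} $\ell\neq p$.

Suppose that $f$ is not an $\ell$-th power. Then $k(X)[x_0^{\pm1}][z]/(z^\ell-f)$ is a normal domain, graded with $\deg z=a/\ell$. The integral closure $R'$ of $R$ in this ring is graded and finite over $R$. Since $Y$ is normal, the part of $\Spec R'$ above $Y$ is obtained locally by adjoining an $\ell$-th root of the unit $u_\alpha$. It is thus a $\mu_\ell$-torsor, contrary to Lemma \ref{lem:etale}.

\smallskip
In both cases $f=g^\ell$, where $g$ is homogeneous of some degree $b\in\ZZ$. By normality $D_Y=\operatorname{div}(g)$, and so $\cO_X(D)\cong\cO_X(b)$. This proves (1).

For (2), we use the self-intersection formula, as Arrondo and Caravantes \cite{AC} do for smooth varieties. Let $\iota\colon X\to\PP^N$ be the inclusion, $h$ the hyperplane class, and $d=\deg X$. For every $\gamma\in\operatorname{CH}_*(X)$ we have $\iota^*\iota_*\gamma=c_c(\cN)\cap\gamma$ by \cite[Corollary 6.3]{Ful}. Taking $\gamma=[X]$ gives $c_c(\cN)\cap[X]=d\,h^c\cap[X]$. Now let $D$ be a Cartier divisor, and put $\delta=D\cdot h^{n-1}$. Taking $\gamma=D\cap[X]$ gives
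$$\delta\,h^{c+1}\cap[X]=c_c(\cN)\cap D\cap[X]=d\,h^cD\cap[X].$$
So $D'=dD-\delta h$ satisfies $h^cD'\cap[X]=0$. Since $n-2\geq c$, we get $D'\cdot h^{n-1}=(D')^2\cdot h^{n-2}=0$. By Theorem \ref{thm:index}, a positive multiple of $D'$ lies in $\Pic^0(X)$, which is zero because $H^1(X,\cO_X)=0$. Hence the class of $D$ in $\Pic(X)/\ZZ\cdot\cO_X(1)$ is torsion, and it vanishes by (1).
\end{proof}

\section{Bounds on Frobenius amplitude}\label{sec:amp}

This section proves Theorem \ref{main:amp} and shows that the condition $ic<n$ in Theorem \ref{thm:kodaira} cannot be relaxed.

\begin{definition}[cf. \cite{Ara}]\label{def:amp}
Let $E$ be a vector bundle on a projective scheme $X$. It is \textit{$p$-ample} if, for each coherent sheaf $\cG$, the sheaf $E^{(q)}\otimes\cG$ is globally generated for $q\gg0$. Its \textit{Frobenius amplitude} $\phi(E)$ is the least $l\geq0$ such that, for each vector bundle $\cG$, we have $H^i(X,E^{(q)}\otimes\cG)=0$ for $i>l$ and $q\gg0$.
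\end{definition}

Our examples live on Grassmannians, as do Demailly's examples of nonvanishing for symmetric powers over $\mathbb C$ \cite{Dem}. The use of Frobenius pullbacks of tautological sequences goes back to \cite{LR}.

\begin{lemma}\label{lem:grass}
Let $c\geq2$ and $m\geq0$. Let $G_m$ be the Grassmannian of $c$-dimensional subspaces of $k^{c+m}$, with tautological subbundle $S_m$ and $\cO(-1)=\det S_m$. Then
$$H^m\big(G_m,S_m^{(p^{m+1})}(-w)\big)\neq0\qquad\text{for } w=1,2.$$
\end{lemma}
\begin{proof}
We use induction on $m$. Since $G_0$ is a point, we may assume $m\geq1$. Put $q=p^{m+1}$, write $k^{c+m}=k^{c+m-1}\oplus ku$, and consider
$$B=\{(U,U')\in G_{m-1}\times G_m\mid U'\subset U\oplus ku\},$$
with projections $\pi$ to $G_{m-1}$ and $\rho$ to $G_m$.

The spaces $U\oplus ku$ are exactly the $(c+1)$-dimensional subspaces containing $u$. So $B$ parametrizes a point $U'\in G_m$ together with a line in $k^{c+m}/U'$ containing the image of $u$. That is, $\rho$ is the blowup along the smooth subvariety $\{U'\mid u\in U'\}$ of codimension $m$. In particular, $R\rho_*\cO_B=\cO_{G_m}$.

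The map $\pi$ is the $\PP^c$-bundle of hyperplanes in $W=S_{m-1}\oplus\cO$, with tautological sequence
$$0\to\rho^*S_m\to\pi^*W\to\cO_\pi(1)\to0.$$
Hence $\rho^*\cO(-1)=\pi^*\cO(-1)\otimes\cO_\pi(-1)$. Pulling back by Frobenius and twisting, we obtain
$$0\to\rho^*\big(S_m^{(q)}(-w)\big)\to\pi^*\big(W^{(q)}(-w)\big)\otimes\cO_\pi(-w)\to\pi^*\cO(-w)\otimes\cO_\pi(q-w)\to0.$$
The middle term has no cohomology, since $1\leq w\leq c$. Also $R\pi_*\cO_\pi(q-w)=\Sym^{q-w}W$. Therefore
$$H^m\big(G_m,S_m^{(q)}(-w)\big)\cong\bigoplus_{l=0}^{q-w}H^{m-1}\big(G_{m-1},(\Sym^lS_{m-1})(-w)\big).$$

The index $l=p^m$ occurs, because $q-p^m\geq2$. The quotient of $\Sym^{p^m}S_{m-1}$ by $S_{m-1}^{(p^m)}$ has the form $M(S_{m-1})$ with $M$ polynomial. We have $H^{m-2}(G_{m-1},M(S_{m-1})(-w))=0$. This is trivial for $m=1$. For $m\geq2$ it is Theorem \ref{thm:kodaira} with $X=P=G_{m-1}$ and $E=S_{m-1}^*$, as $\dim G_{m-1}=(m-1)c$. So the summand with $l=p^m$ contains $H^{m-1}(G_{m-1},S_{m-1}^{(p^m)}(-w))$, which is nonzero by induction.
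\end{proof}

\begin{theorem}\label{thm:amp}
Let $E$ be a $p$-ample vector bundle of rank $c\geq1$ on a projective scheme $X$ of dimension $n\geq1$. Then
$$\phi(E)\leq n-1-\floor*{\frac{n-1}{c}}.$$
For all $n$ and $c$, equality holds for some $p$-ample bundle on a smooth variety over $k$.
\end{theorem}
\begin{proof}
Fix an ample line bundle $L$ and a power $q_0$ of $p$ such that $E_0=E^{(q_0)}\otimes L^{-1}$ is globally generated. Then $E^{(qq_0)}=\big((E_0^*)^{(q)}\big)^*\otimes L^q$. For a vector bundle $\cG$ and $q\gg0$, Corollary \ref{cor:serre}(1) gives $H^{n-i}(X,E^{(qq_0)}\otimes\cG)=0$ for all $i\leq\floor{(n-1)/c}$. This is the asserted bound.

For $c=1$ the bound is zero, so assume $c\geq2$. Put $m=1+\floor{(n-1)/c}$, so that $n\leq cm$ and the bound is $n-m$. On $G_m$, let
$$E=(S_m^*)^{(p^{m+1})}(1).$$
This is a globally generated bundle twisted by an ample line bundle, so it is $p$-ample, as are its restrictions. Lemma \ref{lem:grass} gives $H^m(G_m,E^*)\neq0$. By \eqref{eq:split}, $H^m(G_m,(E^*)^{(q)})\neq0$ for every $q$. Serre duality now gives $\phi(E)\geq cm-m$.

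Restriction to a very ample divisor lowers Frobenius amplitude by at most one \cite[Lemma 6.1]{Kee}. If $X\subseteq G_m$ is a smooth intersection of $cm-n$ general hyperplanes, it follows that $\phi(E|_X)\geq n-m$.
\end{proof}

In particular, the ample bundle $E$ on $G_m$ has rank $c$ and amplitude $(c-1)m$. So ample bundles of rank two have unbounded Frobenius amplitude in each characteristic. Their zero loci show that Theorem \ref{thm:kodaira} is sharp for proper subvarieties, even when $M$ is trivial.

\begin{example}\label{ex:sharp}
Take $c=2$ and $m\geq2$, and let $E$ be the bundle on $G_m$ constructed above. As $E(-1)$ is globally generated and $\cO(1)$ is very ample, the sections of $E$ generate its first-order jets at every point. A dimension count then shows that a general section has a smooth zero scheme $X$ of dimension $n=2m-2$. Its normal bundle is $E|_X$, and its ideal sheaf has the resolution
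$$0\to\det E^*\to E^*\to\cI\to0.$$
Negative line bundles on $G_m$ have no cohomology below degree $2m$, and $\cO_{G_m}$ has no higher cohomology. Since $m+1<2m$, we get $H^1(\cI)=H^1(E^*)$, which vanishes by Theorem \ref{thm:kodaira}. So $X$ is connected. For the same reasons, Lemma \ref{lem:grass} gives
$$H^{m-1}(X,\cO_X(-w))\cong H^m(G_m,E^*(-w))\neq0\qquad\text{for }w=0,1.$$
Thus $H^i(X,\cO_X(-1))$ vanishes for $2i<n$ by Theorem \ref{thm:kodaira}, and it is nonzero for $2i=n$. For $m=2$, this is a smooth surface in $\PP^5$ with $H^1(X,\cO_X(-1))\neq0$.
\end{example}

\section{Questions and Further Directions}\label{sec:questions}

Theorem \ref{main:pic} holds in the same range as over $\mathbb C$, but Theorem \ref{main:hodge} in general does not reach Barth's range.

\begin{question}\label{q:range}
Let $X\subset\PP^N_k$ be smooth of dimension $n$ and codimension $c$. Is $H^i(\PP^N,\Omega^j_{\PP^N})\to H^i(X,\Omega^j_X)$ an isomorphism for all $i+j\leq n-c$?
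\end{question}

The first case we cannot decide is total degree two for a fourfold in $\PP^6$. Example \ref{ex:sharp} with $m=3$ is a fourfold of codimension two with $H^2(X,\cO_X)\neq0$. A positive answer must therefore use more than the $F$-splitting of the ambient space and the global generation of $\cN(-1)$.

Lemma \ref{lem:diagonal} needs global sections, which an ample bundle may lack even after Frobenius pullback. This is the only reason for the $p$-ampleness hypothesis in Theorem \ref{thm:amp}.

\begin{question}
Does the bound of Theorem \ref{thm:amp} hold for every ample vector bundle?
\end{question}

\end{document}
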